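\documentclass[a4paper]{amsart}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm,hcentering]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{maint}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\tor}{\mathrm{tor}}

\title[Fundamental groups of LCK manifolds]{On the fundamental groups of compact locally conformally Kähler manifolds}
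\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every finitely presented group $G$ and every $n\geq 9$, the group $G\times\ZZ$ is the fundamental group of a compact locally conformally Kähler manifold of complex dimension $n$. In particular, such manifolds can have non-trivial Massey products of any length in degree one, and their Malcev completions are arbitrary up to a one-dimensional central factor. The examples are built by toric geometry from the right-angled hyperbolic dodecahedron.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric on a complex manifold is \emph{locally conformally Kähler} (LCK) if its fundamental form satisfies $d\omega=\theta\wedge\omega$ for a closed $1$-form $\theta$, called the Lee form. It is \emph{strict} if $\theta$ is not exact. In that case the metric is conformal, on a covering, to a Kähler metric on which the deck group acts by homotheties that are not all isometries. Apart from certain Inoue surfaces and their blow-ups, all the classical compact complex surfaces are LCK \cite{Bel}, \cite{Bru}. LCK manifolds are therefore a natural class in which to look for higher-dimensional versions of the topological restrictions that hold for surfaces.

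These restrictions are severe. Cirici \cite{Cir} showed that Massey products of degree one classes on a compact complex surface are trivial in lengths greater than three, and that the real Malcev completion of the fundamental group of a non-Kähler surface depends only on $b_1$. Bounds of the same kind hold in every dimension for compact Kähler manifolds \cite{DGMS} and for smooth algebraic varieties \cite{Mor}. We show that there is no such bound for LCK manifolds, and that their fundamental groups are as general as finitely presented groups.

\begin{maint}
Let $n\geq 9$. Then:
\begin{enumerate}
\item For every finitely presented group $G$ there is a compact strict LCK manifold $M$ of complex dimension $n$ with
\[\pi_1(M)\cong G\times\ZZ.\]
Its Lee class is a non-zero multiple of the projection to $\ZZ$.
\item More generally, if a finitely presented group has a central element of infinite order in its abelianization, then it is the fundamental group of a compact strict LCK manifold of complex dimension $n$.
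\item For every $k\geq 3$ there is a compact strict LCK manifold $M$ of complex dimension $n$ with a non-trivial Massey product of length $k$ from $H^1(M;\RR)$ to $H^2(M;\RR)$.
\end{enumerate}
\end{maint}

Thus every finitely presented group is the fundamental group of a Kähler manifold with a cocompact holomorphic homothety. If $\mathfrak g$ is the real Malcev Lie algebra of any finitely presented group, then $\mathfrak g\oplus\RR$ is that of a compact LCK manifold. There are also compact LCK manifolds whose fundamental group has unsolvable word problem.

The factor $\ZZ$ cannot be omitted. A compact LCK manifold with $b_1=0$ is Kähler, so its fundamental group is subject to the many constraints on Kähler groups \cite{ABCKT}. A lower bound on the dimension is also needed, since all three statements fail for surfaces by \cite{Cir}. We do not know what happens for $3\leq n\leq 8$.

The theorem is an LCK counterpart of the realization theorems of Taubes for complex threefolds \cite{Tau} and of Gompf for symplectic manifolds \cite{Gom}. The earlier evidence in LCK geometry pointed the other way. Up to bimeromorphic equivalence, the standard compact strict LCK manifolds form three families \cite{OVbook}. Manifolds with potential deform to Vaisman manifolds, and their fundamental groups are central extensions of those of projective orbifolds \cite{OVtop}. Inoue surfaces and Oeljeklaus--Toma manifolds \cite{OT} have polycyclic fundamental groups. Kato manifolds have fundamental group $\ZZ$. Moreover, Kokarev and Kotschick \cite{KK} extended the Siu--Beauville fibration theorem to a special class of LCK manifolds, and deduced restrictions on their fundamental groups. Our examples show that this fibration theorem fails for general LCK manifolds (Proposition \ref{nofibration}). They are not products, as a product of compact complex manifolds of positive dimension is never strict LCK \cite{Sta}.

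Two lines of work underlie the construction. The first is the theorem of Panov and Petrunin \cite{PP} that every finitely presented group is obtained by killing the torsion in a finite index subgroup $\Gamma$ of the reflection group of the right-angled dodecahedron. They used a four-dimensional version of it to reprove the theorem of Taubes, and Kapovich \cite{Kap} applied a variant to singular projective surfaces. The second is the construction of complex spaces as quotients of open subsets of toric varieties with infinite fans. It produces the cusp singularities of Tsuchihashi \cite{Tsu83}, and the compact non-Kähler manifolds of Tsuchihashi \cite{Tsu87} and Sankaran \cite{San}, whose fundamental groups are free abelian. LCK metrics on toric Kato manifolds, which have fundamental group $\ZZ$, were studied in \cite{IOPR}, following Brunella \cite{Bru}.

Our strategy is as follows. The group $\Gamma$ is defined over $\QQ(\sqrt5)$. Hence it acts on a lattice $N$ with $N\otimes\RR=E\oplus F$, where $E$ is Lorentzian and $F$ is Euclidean. A unit of $\QQ(\sqrt5)$ gives an automorphism $u$ of $N$ which commutes with $\Gamma$, expands $E$ and does not expand $F$. Let $V\subset E$ be the open future cone. We construct a convex function on $V\times F$ which is invariant under $\Gamma$, is rescaled by $u$, and is piecewise linear on $V\times(F\smallsetminus 0)$. Its domains of linearity form a fan. The quotient of an open subset of the associated toric variety by $\Gamma\times\langle u\rangle$ is compact, and a perturbation of the convex function provides automorphic Kähler potentials. The manifold $M$ is a resolution of this quotient.

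The torsion of $\Gamma$ requires care. It must have fixed points in order to die in $\pi_1(M)$. On the other hand, LCK metrics survive blow-ups only along centres on which the Lee class vanishes (cf.\ \cite{OVV}). We meet both requirements by twisting the action by translations of order two, which confines all fixed points to compact toric divisors.

\section{Automorphic potentials on complex spaces}\label{secpot}

We need a form of the LCK condition that passes to finite quotients and to blow-ups of singular spaces. We use continuous potentials, as Varouchas \cite{Var} does in the Kähler case.

All complex spaces are reduced. A function is \emph{pluriharmonic} if it is locally the real part of a holomorphic function. A continuous function $\varphi$ is \emph{strictly plurisubharmonic} (strictly psh) if every point has a neighbourhood with an embedding $z$ into some $\CC^r$ on which $\varphi-\eps|z|^2$ is psh for some $\eps>0$. The same then holds near the point, for a smaller $\eps$, with $z$ replaced by any finite family of holomorphic functions. A finite maximum of strictly psh functions is strictly psh. We recall that a continuous function is psh if and only if it is subharmonic along every holomorphic disc \cite[Theorem 5.3.1]{FN}.

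\begin{defi}
Let a discrete group $\Delta$ act properly and holomorphically on a complex space $X$, and let $\chi:\Delta\to\RR_{>0}$ be a character. A \emph{$\chi$-potential} on $X$ is a family of continuous strictly psh functions $\varphi_i$, defined on the members of an open cover, such that
\[\varphi_i\circ g-\chi(g)\,\varphi_j\]
is pluriharmonic wherever it is defined, for all $i,j$ and all $g\in\Delta$.
\end{defi}

We are free to refine the cover and to add pluriharmonic functions to the $\varphi_i$.

\begin{lemm}\label{descent}
Let $\Gamma=\ker\chi$. A $\chi$-potential on $X$ induces a $\chi$-potential on $X/\Gamma$ for the action of $\Delta/\Gamma$.
\end{lemm}
\begin{proof}
Near the image of $x\in X$, the complex space $X/\Gamma$ is the quotient of a neighbourhood of $x$ by the finite group $\Gamma_x$. Averaging a local potential over $\Gamma_x$ changes it by a pluriharmonic function. The average descends to a continuous function $\varphi$ on the quotient.

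If $z$ is a local embedding of the quotient, then the pull-back of $\varphi-\eps|z|^2$ is psh near $x$ for small $\eps$. Any germ of holomorphic disc in the quotient lifts after a substitution $t\mapsto t^m$. Hence $\varphi-\eps|z|^2$ is subharmonic along discs, and $\varphi$ is strictly psh. Finally, a pluriharmonic germ invariant under a finite group is, by averaging, the real part of an invariant holomorphic germ. So the compatibility conditions descend as well.
\end{proof}

For the rest of this section, $\wt Y\to Y$ is a connected infinite cyclic covering of a compact complex space. We let $u$ generate its deck group and assume $\mu:=\chi(u)\neq1$. The next lemma is well known for manifolds \cite{OVV}.

\begin{lemm}\label{blowup}
Let $\pi:Y'\to Y$ be the blow-up of a closed subspace $Z$ over which the covering is trivial. If $\wt Y$ has a $\chi$-potential, then so does the induced covering of $Y'$.
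\end{lemm}
\begin{proof}
Since $Z$ is compact, the covering is trivial over a neighbourhood $\Omega$ of $Z$. Denote its sheets by $\Omega_k=u^k\Omega_0$. Cover $Y$ by finitely many open sets on which the ideal of $Z$ has generators $f_a=(f_{a,0},f_{a,1},\dots)$. We take one of these sets to be $Y\smallsetminus Z$, with generator $1$, and the others to lie in $\Omega$. For a smooth partition of unity $\rho_a$, the function $\psi=\sum_a\rho_a\log|f_a|^2$ has compact support in $\Omega$. If $e$ is a local equation of the exceptional divisor, then
\[\psi_e:=\psi\circ\pi-\log|e|^2=\sum_a(\rho_a\circ\pi)\log|f_a/e|^2\]
is continuous. Changing $e$ changes it by a pluriharmonic function.

Let $y'\in Y'$ lie over $y$, and let $z$ be an embedding of a neighbourhood of $y$. Choose $a$ with $\rho_a(y)>0$. After reordering the generators we may take $e=f_{a,0}$. Then $z$ and the functions $w_j=f_{a,j}/f_{a,0}$ embed a neighbourhood of $y'$. Extend each $\rho_b$ to a smooth function of $z$, and each $f_b/e$ to a holomorphic map of $(z,w)$, with $f_a/e$ extended as $(1,w)$. This extends $\psi_e$ to a smooth function of $(z,w)$. On the slice $z=z(y)$, the extension is the sum of $\rho_a(y)\log(1+|w|^2)$ and a psh function. So its Levi form at $y'$ is positive definite in the $w$-directions, and $A|z|^2+\psi_e$ is strictly psh near $y'$ for large $A$.

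It follows that if $\varphi$ is strictly psh near $y$, then $\varphi\circ\pi+\eps\psi_e$ is strictly psh on a fixed neighbourhood of $y'$ for all small $\eps>0$. Take as new potentials the functions $\varphi_i\circ\pi+\eps\mu^k\psi_e$ over $\Omega_k$, and $\varphi_i\circ\pi$ away from the support of $\psi$. They satisfy the compatibility conditions. Since $Y'$ is compact, a single $\eps$ works everywhere.
\end{proof}

\begin{lemm}\label{smoothing}
If $Y$ is smooth and $\wt Y$ has a $\chi$-potential, then $Y$ has a strict LCK metric. Its Lee class is a non-zero multiple of the class of the covering.
\end{lemm}
\begin{proof}
We apply Richberg's smoothing \cite{Ric} equivariantly. Cover $Y$ by finitely many coordinate balls $\{|z|<1\}$, each so small that a potential $\varphi$ is defined near a lift of $\{|z|\leq2\}$. Fix one of them, and choose $\delta>0$ such that $\varphi-\delta|z|^2$ is strictly psh there. Let $\varphi'$ be a regularization of $\varphi$ by convolution with $|\varphi'-\varphi|<\delta/2$. Then $\varphi''=\varphi'+\delta(2-|z|^2)$ is smooth and strictly psh. It is greater than $\varphi+\delta/2$ for $|z|\leq1$, and less than $\varphi-\delta/2$ for $|z|^2\geq3$.

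A regularized maximum of $\varphi$ and $\varphi''$ \cite[Lemma I.5.18]{Dem} is therefore strictly psh, is smooth on the unit ball and wherever $\varphi$ is smooth, and differs from $\varphi$ by a compactly supported function. Extend this difference to a function $\beta$ on $\wt Y$, supported on the lifts of the chart, with $\beta\circ u=\mu\beta$. Add $\beta$ to all the potentials. After doing this for each ball in turn, the potentials are smooth.

The forms $\mathbf{i}\partial\bar\partial\varphi_i$ now glue to a Kähler form $\wt\omega$ with $u^*\wt\omega=\mu\wt\omega$. Choose a smooth function $f$ on $\wt Y$ with $f\circ u=f-\log\mu$. Then $e^f\wt\omega$ descends to an LCK form on $Y$ with Lee form $df$.
\end{proof}

\begin{prop}\label{resolution}
Assume that $Y$ is normal, that $\wt Y$ has a $\chi$-potential, and that the singular locus of $\wt Y$ lies in a countable union of compact analytic subsets. Then there is a finite composition of blow-ups $M\to Y$, with centres lying over the singular locus, such that $M$ is a compact strict LCK manifold. Its Lee class is a non-zero multiple of the class of the induced covering.
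\end{prop}
\begin{proof}
By resolution of singularities \cite{AHV}, \cite{BM}, there is a finite sequence of blow-ups $M=Y_r\to\dots\to Y_0=Y$ with $M$ smooth, whose centres $Z_i\subset Y_i$ are smooth and lie over the singular locus of $Y$. Blowing up their components one at a time, we may assume that the $Z_i$ are connected.

Let $C$ be a connected component of the preimage of $Z_i$ in the induced covering $\wt Y_i$. A connected complex manifold is not a countable union of proper analytic subsets. Hence $C$ maps into a single compact analytic subset of $\wt Y$. Since $\wt Y_i\to\wt Y$ is proper, $C$ is compact. So no non-trivial power of $u$ preserves $C$, and the covering is trivial over $Z_i$. We conclude by Lemmas \ref{blowup} and \ref{smoothing}.
\end{proof}

\section{An action of the dodecahedral group on a torus}\label{secgroup}

Let $\lambda=(1+\sqrt5)/2$ and $\Oo=\ZZ[\lambda]$. On $\QQ(\sqrt5)^4$ consider the bilinear form
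\[\langle x,y\rangle=-\lambda x_0y_0+x_1y_1+x_2y_2+x_3y_3.\]
Let $\alpha_1,\dots,\alpha_{12}$ be the vectors $(1,v)$, where $v$ runs over the cyclic permutations of $(0,\pm1,\pm\lambda)$. These $v$ are the vertices of a regular icosahedron. We have $\langle\alpha_i,\alpha_i\rangle=2$. For $i\neq j$, the product $\langle\alpha_i,\alpha_j\rangle$ is $0$ for adjacent vertices, $-2\lambda^2$ for opposite vertices, and $-2\lambda$ otherwise. Hence $\Lambda:=\sum_i\Oo\alpha_i$ is a free abelian group of rank $8$ with
\begin{equation}\label{even}
\langle\Lambda,\Lambda\rangle\subseteq2\Oo.
\end{equation}
It is preserved by the group $W$ generated by the reflections $s_i(x)=x-\langle x,\alpha_i\rangle\alpha_i$.

The two real embeddings of $\QQ(\sqrt5)$ give a $W$-invariant splitting $\Lambda\otimes_\ZZ\RR=E\oplus E'$. The form has signature $(3,1)$ on $E$. It is positive definite on $E'$, because the conjugate of $-\lambda$ is $1/\lambda$. Put
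\[V=\{y\in E;\ \langle y,y\rangle<0,\ y_0>0\},\qquad \|y\|=\sqrt{-\langle y,y\rangle},\qquad \HH^3=\{y\in V;\ \|y\|=1\}.\]
The inequalities $\langle y,\alpha_i\rangle\leq0$ define the regular right-angled dodecahedron in the hyperbolic space $\HH^3$. So $W$ acts properly and cocompactly on $\HH^3$. It is presented by the relations $s_i^2=1$, and $s_is_j=s_js_i$ for adjacent faces. Every non-trivial element of finite order is conjugate to the product of the reflections in one, two or three faces with a common point. In particular, it has order two.

For a subgroup $\Gamma\subseteq W$, denote by $\Gamma_\tor$ the normal subgroup generated by its elements of finite order. Then $\Gamma/\Gamma_\tor$ is the fundamental group of the topological space $\HH^3/\Gamma$ \cite{Arm}. The following is Theorem 1.4 of \cite{PP}.

\begin{theo}[Panov--Petrunin]\label{PP}
For every finitely presented group $G$ there is a subgroup of finite index $\Gamma\subseteq W$ with $\Gamma/\Gamma_\tor\cong G$.
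\end{theo}

Fix $n\geq9$ and let
\[N:=\Lambda\oplus\ZZ^{n-8},\qquad N_\RR=E\oplus F,\qquad F:=E'\oplus\RR^{n-8}.\]
We let $W$ act trivially on $\ZZ^{n-8}$. It then preserves the Euclidean norm $|\cdot|$ on the orthogonal sum $F$. Let $u$ be the automorphism of $N$ which is the identity on $\ZZ^{n-8}$, and which acts on $\Lambda$ as multiplication by the unit
\[\eta:=\lambda^3=2\lambda+1=2+\sqrt5.\]
It commutes with $W$, and acts by $\eta$ on $E$ and by $-\eta^{-1}$ on $E'$. Therefore
\begin{equation}\label{uF}
\eta^{-1}|x|\leq|ux|\leq|x|\qquad\text{for all }x\in F.
\end{equation}

\begin{lemm}\label{twist}
There is a homomorphism $c:W\to N_\RR/N$ such that $\vartheta\mapsto\gamma\vartheta+c(\gamma)$ defines an action of $W$ on the torus $N_\RR/N$ with the following properties:
\begin{enumerate}
\item It commutes with $u$.
\item No non-trivial element of finite order has a fixed point.
\end{enumerate}
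\end{lemm}
\begin{proof}
Let $e_0=(1,0,0,0)\in\Lambda\otimes\QQ$, and let $e_*$ be the first basis vector of $\ZZ^{n-8}$. Note that $2e_0\in\Lambda$, as it is the sum of two opposite $\alpha_i$. The ring $\Oo/2\Oo$ has four elements, and the faces of a dodecahedron can be coloured with four colours. So we may choose $t_1,\dots,t_{12}\in\Oo$ with $t_i\not\equiv t_j$ modulo $2\Oo$ for adjacent faces. Set
\[c_i:=t_ie_0+\tfrac12e_*.\]
The vectors $2c_i$, $\ s_jc_i-c_i=\lambda t_i\alpha_j$ and $uc_i-c_i=2\lambda t_ie_0$ all lie in $N$. Hence the classes of the $c_i$ have order two and are fixed by $W$ and by $u$. It follows that $s_i\mapsto c_i$ defines a homomorphism $c$, that the given formula defines an action, and that (1) holds.

A product of one or three reflections translates the circle $\RR e_*/\ZZ e_*$ by $\frac12$, so it has no fixed point. It remains to consider $s_is_j$ for two adjacent faces. Let $k$ be the third face at an end of their common edge, so that $\alpha_k$ is orthogonal to $\alpha_i$ and $\alpha_j$. By \eqref{even}, pairing the $\Lambda$-component with $\alpha_k$ defines a homomorphism
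\[N_\RR/N\longrightarrow(\Oo\otimes_\ZZ\RR)/2\Oo.\]
It is invariant under the linear map $s_is_j$, and it sends $c_i+c_j$ to $-\lambda(t_i+t_j)\neq0$. This proves (2).
\end{proof}

From now on we fix a subgroup of finite index $\Gamma\subseteq W$, and a compact set $P\subset\HH^3$ whose $\Gamma$-translates cover $\HH^3$. We put
\[\Delta:=\Gamma\times\langle u\rangle,\qquad \mu:=\tfrac15,\qquad \chi(\gamma u^k):=\mu^k.\]
Note that $\mu\eta<1$. The group $\Delta$ acts linearly on the open cones
\[D:=V\times F\qquad\text{and}\qquad D^\circ:=V\times(F\smallsetminus0).\]
To a point $\xi=(y,x)\in D$ we attach its \emph{position} $y/\|y\|\in\HH^3$, its \emph{height} $\|y\|$ and its \emph{slope} $|x|/\|y\|$. The group $\Gamma$ preserves height and slope. The map $u$ preserves the position, multiplies the height by $\eta$, and multiplies the slope by a factor between $\eta^{-2}$ and $\eta^{-1}$. Looking at position and height, we see that $\Delta$ acts properly on $D$. Looking at position and slope, we see that it acts properly on $D^\circ/\RR_{>0}$.

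\section{An invariant fan}\label{secfan}

We say that a linear form on $N_\RR$ is \emph{admissible} if it can be written as
\[\ell(y,x)=\langle a,y\rangle+b\cdot x,\qquad\text{with }a\in V\text{ and }b\in F.\]
Admissible forms make up an open subset of $N_\RR^*$. Recall that for $a,y\in V$ we have $\langle a,y\rangle=-\|a\|\|y\|\cosh d$, where $d$ is the distance between $a/\|a\|$ and $y/\|y\|$ in $\HH^3$. We let $\Delta$ act on linear forms by
\[g*\ell:=\chi(g)\,\ell\circ g^{-1}.\]
This action preserves admissibility, and also rationality with respect to $N$. For $g=\gamma u^k$ we have
\begin{equation}\label{formula}
(g*\ell)(y,x)=\mu^k\bigl(\eta^{-k}\langle a,\gamma^{-1}y\rangle+b\cdot\gamma^{-1}u^{-k}x\bigr).
\end{equation}

\begin{lemm}\label{finite}
Let $\ell$ be admissible, let $Q\subset D$ be compact, and let $C\geq0$ and $\eps>0$. Then
\[g*\ell+C\chi(g)<\eps\quad\text{on }Q\]
for all but finitely many $g\in\Delta$.
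\end{lemm}
\begin{proof}
Write $g=\gamma u^k$ and use \eqref{uF} and \eqref{formula}. For $k\geq0$, the left-hand side is at most $(\mu\eta)^k|b||x|+C\mu^k$. This tends to $0$ as $k\to+\infty$, uniformly on $Q$ and in $\gamma$. For $k\leq0$, it is at most
\[\mu^k\bigl(-\eta^{-k}\|a\|\|y\|+|b||x|+C\bigr),\]
which is negative on $Q$ once $-k$ is large. This leaves finitely many values of $k$. For each of them, $\langle a,\gamma^{-1}y\rangle$ tends to $-\infty$ uniformly on $Q$ as $\gamma$ leaves the finite subsets of $\Gamma$, while the other terms stay bounded.
\end{proof}

Rational forms are dense in $N_\RR^*$. So we may choose a finite set $S_0$ of rational admissible forms such that for every $x\in F$, the component $b$ of some member of $S_0$ satisfies $b\cdot x\geq|x|$. Let
\[S:=\Delta*S_0\qquad\text{and}\qquad h(\xi):=\sup_{\ell\in S}\ell(\xi)\quad\text{for }\xi\in D.\]
By Lemma \ref{finite}, $h$ is finite. It is convex and homogeneous of degree one, and $h\circ g=\chi(g)h$ for all $g\in\Delta$.

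\begin{lemm}\label{hprops}
The function $h$ has the following properties:
\begin{enumerate}
\item We have $h\geq0$ on $D$ and $h>0$ on $D^\circ$.
\item On a compact subset of $D^\circ$, the supremum defining $h$ is attained everywhere, and only finitely many members of $S$ attain it at some point.
\item If $\ell$ is admissible, then the points of height one in $D$ at which $h\leq\ell$ form a compact subset of $D^\circ$.
\end{enumerate}
\end{lemm}
\begin{proof}
Given $(y,x)\in D$, choose $\gamma$ with $\gamma^{-1}y/\|y\|\in P$. By \eqref{formula} and the choice of $S_0$, there is a constant $C_0$, depending only on $P$ and $S_0$, such that
\begin{equation}\label{lower}
h(y,x)\geq\mu^k\bigl(|u^{-k}x|-C_0\,\eta^{-k}\|y\|\bigr)\qquad\text{for all }k\in\ZZ.
\end{equation}
For $k\geq0$ we have $|u^{-k}x|\geq|x|$, and taking $k$ large gives (1). Statement (2) follows from (1) and Lemma \ref{finite}.

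For (3), assume that $\|y\|=1$ and $h(y,x)\leq\ell(y,x)=\langle a,y\rangle+b\cdot x$. Since $h\geq0$, we get
\begin{equation}\label{squeeze}
\|a\|\leq-\langle a,y\rangle\leq|b||x|.
\end{equation}
Choose $j>0$ with $(\mu\eta)^{-j}\geq|b|+1$. Then \eqref{uF} and \eqref{lower} for $k=-j$ give
\[|b||x|\geq h(y,x)\geq(|b|+1)|x|-C_0(\eta/\mu)^j.\]
So $|x|$ is bounded above. By \eqref{squeeze}, $|x|$ is also bounded away from zero, and $y$ stays in a bounded subset of $\HH^3$. The set in question is closed, so it is compact.
\end{proof}

\begin{prop}\label{fan}
There is a $\Delta$-invariant fan $\Sigma$ of strictly convex rational polyhedral cones in $N_\RR$ such that:
\begin{enumerate}
\item Its support is $D^\circ\cup\{0\}$, it is locally finite on $D^\circ$, and it has finitely many $\Delta$-orbits of cones.
\item Every maximal cone $\sigma$ has dimension $n$, and $\sigma\smallsetminus0=\{\xi\in D;\ h(\xi)=\ell_\sigma(\xi)\}$ for a unique $\ell_\sigma\in S$. Moreover, $\ell_{g\sigma}=g*\ell_\sigma$.
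\end{enumerate}
\end{prop}
\begin{proof}
For $\ell\in S$ let $\sigma_\ell=\{0\}\cup\{\xi\in D;\ h(\xi)\leq\ell(\xi)\}$. This is a convex cone on which $h=\ell$, and it contains no line. By (3) of Lemma \ref{hprops}, it is closed in $N_\RR$ and is the cone over a compact subset of $D^\circ$.

Assume that $\sigma_\ell$ has dimension $n$. On a conical neighbourhood of $\sigma_\ell\smallsetminus0$, the function $h$ is the maximum of finitely many $\ell_1,\dots,\ell_r\in S$. Let $\sigma'$ be the rational polyhedral cone defined by $\ell_i\leq\ell$ for all $i$. Then $\sigma_\ell\smallsetminus0$ is open and closed in the connected set $\sigma'\smallsetminus0$, and so $\sigma_\ell=\sigma'$.

By (2) of Lemma \ref{hprops}, the cones $\sigma_\ell$ form a locally finite closed cover of $D^\circ$. Hence those of dimension $n$ already cover $D^\circ$. The intersection $\sigma_\ell\cap\sigma_{\ell'}$ is the face of $\sigma_\ell$ cut out by the form $\ell-\ell'$, which is non-negative on $\sigma_\ell$. So the $n$-dimensional cones $\sigma_\ell$ and their faces form a fan. The remaining statements follow from $g\sigma_\ell=\sigma_{g*\ell}$.
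\end{proof}

\section{A compact toroidal quotient}\label{secquot}

We refer to \cite{Oda} for toric varieties associated with infinite fans. Let $T=N\otimes\CC^*$. We identify it with $(N_\RR/N)\times N_\RR$ through $(\vartheta,\xi)\mapsto\exp(2\pi\mathbf{i}\vartheta-\xi)$, and write $\ord:T\to N_\RR$ for the second projection. The character $z^m$ defined by $m\in N^*$ then satisfies
\[|z^m|=e^{-m(\ord z)}.\]
The toric variety $X_\Sigma\supset T$ is a normal Hausdorff complex space, covered by affine charts $U_\sigma$. Its boundary $\partial X:=X_\Sigma\smallsetminus T$ is a countable union of divisors, one for each ray of $\Sigma$. Each ray lies in the open set $D^\circ$, where $\Sigma$ is locally finite, so its star defines a finite complete fan. Hence \emph{all these divisors are compact}.

Suppose that a sequence $z_j\in T$ converges to a point in the orbit of a cone $\tau$. Then $m(\ord z_j)$ is bounded for $m\in\tau^\perp\cap N^*$, and it tends to $+\infty$ for every other $m\in\tau^\vee\cap N^*$. It follows that
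\begin{equation}\label{limit}
\ord z_j=\sum_v r_{j,v}\,v+O(1),\qquad\text{with }r_{j,v}\to+\infty\text{ for all }v,
\end{equation}
where $v$ runs over the generators of the rays of $\tau$. In particular, every point of $\partial X$ has a neighbourhood $\Omega$ in $X_\Sigma$ such that
\begin{equation}\label{nbhd}
\ord(\Omega\cap T)\subseteq[1,\infty)\cdot Q\qquad\text{for some compact set }Q\subset D^\circ.
\end{equation}
Therefore
\[X:=\ord^{-1}(D)\cup\partial X\]
is a connected open subset of $X_\Sigma$.

We let $\Delta$ act on $T$ by
\[\gamma u^k\cdot(\vartheta,\xi):=\bigl(\gamma u^k\vartheta+c(\gamma),\ \gamma u^k\xi\bigr),\]
with $c$ as in Lemma \ref{twist}. Each of these maps is the composite of a group automorphism preserving $\Sigma$ and a translation. So the action extends holomorphically to $X_\Sigma$. It preserves $X$, and we have $\ord(gz)=g\ord z$ and $gU_\sigma=U_{g\sigma}$.

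\begin{lemm}\label{action}
The action of $\Delta$ on $X$ is proper and cocompact, and it is free on $X\cap T$.
\end{lemm}
\begin{proof}
For properness, we show that any two points $p,p'\in X$ have open neighbourhoods $\Omega,\Omega'$ such that $g\Omega$ meets $\Omega'$ for only finitely many $g$. If $g\Omega$ meets $\Omega'$, then it does so in the dense subset $T$. When $p,p'\in T$, the claim follows from the properness of the action on $D$. When $p,p'\in\partial X$, it follows from \eqref{nbhd} and the properness of the action on $D^\circ/\RR_{>0}$.

In the remaining case we may assume that $p\in T$ and $p'\in\partial X$. We must consider the elements $g=\gamma u^k$ which send some point $\xi$ of a compact set $Q\subset D$ into $[1,\infty)\cdot Q'$, where $Q'\subset D^\circ$ is compact. The height and the slope of $\xi$ are bounded above, while those of $g\xi$ are bounded away from zero. Comparing heights bounds $k$ from below, and comparing slopes bounds it from above. Comparing positions leaves finitely many $\gamma$.

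For cocompactness, let $\xi\in D$. After applying an element of $\Delta$, its position is in $P$ and its height is in $[1,\eta]$. If its slope is greater than $1$, we apply $u$ until the slope first becomes at most $1$. Hence every orbit in $D$ meets $Q\cup[1,\infty)\cdot Q'$, where
\[Q=\{(y,x);\ y/\|y\|\in P,\ 1\leq\|y\|\leq\eta,\ |x|\leq\|y\|\},\qquad Q'=P\times\{\eta^{-2}\leq|x|\leq1\}.\]
The set $\ord^{-1}(Q)$ is compact. The set $Q'$ is covered by finitely many maximal cones $\sigma$, and $\ord^{-1}(\sigma)$ lies in the compact subset of $U_\sigma$ where $|z^m|\leq1$ for all $m\in\sigma^\vee\cap N^*$. So $\ord^{-1}([1,\infty)\cdot Q')$ has compact closure in $X_\Sigma$. This closure lies in $X$, because $[1,\infty)\cdot Q'$ is closed in $N_\RR$. We have found a compact subset of $X$ whose image in the Hausdorff space $X/\Delta$ is dense. That image is therefore all of $X/\Delta$.

Finally, stabilizers are finite, so they consist of elements of finite order in $\Gamma$. By (2) of Lemma \ref{twist}, they are trivial at the points of $T$.
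\end{proof}

We now set
\[\wt Y:=X/\Gamma,\qquad Y:=X/\Delta,\qquad Y^\circ:=(X\cap T)/\Delta.\]
The space $Y$ is compact, connected and normal, of dimension $n$. The subset $Y^\circ$ is smooth, and its complement is a proper analytic subset. Since all stabilizers lie in $\Gamma$, the map $\wt Y\to Y$ is an infinite cyclic covering. The singular locus of $\wt Y$ lies in the image of $\partial X$, which is a countable union of compact analytic subsets.

\section{A potential on the quotient}\label{secmetric}

In this section we construct a $\chi$-potential on $X$. Each chart $U_\sigma$ carries a Fubini--Study potential. We add a small multiple of it to $\ell_\sigma$ and take the maximum over all $\sigma$. This is in the spirit of Brunella's construction on Kato surfaces \cite{Bru}, where rescaled potentials are glued along a shell.

For a maximal cone $\sigma$, let $B_\sigma$ consist of $0$ together with the unique minimal set of generators of the monoid $\sigma^\vee\cap N^*$. The characters $z^m$ with $m\in B_\sigma\smallsetminus0$ embed $U_\sigma$ in an affine space.

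\begin{lemm}\label{deltas}
There are numbers $\delta_\sigma>0$, indexed by the maximal cones and satisfying $\delta_{g\sigma}=\chi(g)\delta_\sigma$, such that the forms
\[\ell_{\sigma,m}:=\ell_\sigma-2\delta_\sigma m,\qquad m\in B_\sigma,\]
are admissible and satisfy $\ell_{\sigma,m}(v)\leq h(v)$ for every ray generator $v$ of $\Sigma$, with strict inequality if $v\notin\sigma$.
\end{lemm}
\begin{proof}
The stabilizer of $\sigma$ is finite, since $\Delta$ acts properly on $D^\circ/\RR_{>0}$. So $\chi$ is trivial on it, and it suffices to choose $\delta_\sigma$ for one cone in each orbit. For $v\in\sigma$ the inequality holds for any $\delta_\sigma$, since $m(v)\geq0$. For $v\notin\sigma$ we have $\ell_\sigma(v)<h(v)$.

Choose $\delta>0$ such that all the forms $\ell_\sigma-2\delta m$ are admissible. By (3) of Lemma \ref{hprops} and the local finiteness of $\Sigma$, we have $(\ell_\sigma-2\delta m)(v)<h(v)$ for all but finitely many $v$. For those $v\notin\sigma$ for which this holds, it also holds with $\delta$ replaced by any $\delta_\sigma\in(0,\delta]$. The finitely many other $v\notin\sigma$ are dealt with by taking $\delta_\sigma$ small.
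\end{proof}

Define functions on $D$ by
\[\varphi_\sigma:=\ell_\sigma+\delta_\sigma\log\sum_{m\in B_\sigma}e^{-2m}\qquad\text{and}\qquad\Phi:=\sup_\sigma\varphi_\sigma.\]
We have $\varphi_{g\sigma}\circ g=\chi(g)\varphi_\sigma$, and so $\Phi\circ g=\chi(g)\Phi$. We also have
\begin{equation}\label{sandwich}
\ell_\sigma\leq\varphi_\sigma\leq\max_{m\in B_\sigma}\ell_{\sigma,m}+\delta_\sigma\log\#B_\sigma.
\end{equation}

\begin{lemm}\label{locfinite}
Every point of $X$ has a neighbourhood $\Omega$ such that on $\ord(\Omega\cap T)$, the function $\Phi$ is the maximum of finitely many $\varphi_\sigma$.
\end{lemm}
\begin{proof}
Let $Q\subset D$ be compact and let $\eps>0$. There are finitely many orbits of maximal cones. So by Lemma \ref{finite}, the right-hand side of \eqref{sandwich} is less than $\eps$ on $Q$ for all but finitely many $\sigma$. For such $\sigma$ we get
\begin{equation}\label{small}
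\varphi_\sigma(r\xi)<r\eps\qquad\text{for all }\xi\in Q\text{ and }r\geq1.
\end{equation}

At a point of $\partial X$, take $\Omega$ and $Q\subset D^\circ$ as in \eqref{nbhd}, and let $\eps=\min_Qh>0$. Then $\Phi(r\xi)\geq h(r\xi)\geq r\eps$, so the cones satisfying \eqref{small} do not contribute to the supremum.

At a point of $T$ it suffices, by \eqref{small} with $r=1$, to show that $\Phi>0$ on $D$. On $D^\circ$ we have $\Phi\geq h>0$. At a point $(y,0)$ we have
\[\varphi_{u^k\sigma}(y,0)=\mu^k\varphi_\sigma(\eta^{-k}y,0).\]
This is positive for large $k$, because $\varphi_\sigma(\xi)$ tends to $\delta_\sigma\log\#B_\sigma>0$ as $\xi\to0$.
\end{proof}

\begin{prop}\label{potential}
For each maximal cone $\sigma$, the function $(\Phi-\ell_\sigma)\circ\ord$ extends from $X\cap T$ to a continuous strictly psh function $\Psi_\sigma$ on $X\cap U_\sigma$. These functions form a $\chi$-potential on $X$.
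\end{prop}
\begin{proof}
Let $p\in X\cap U_\sigma$ lie in the orbit of the face $\tau$ of $\sigma$. By Lemma \ref{locfinite}, our function is given near $p$ by the maximum of finitely many of the functions
\[f_{\sigma'}:=(\varphi_{\sigma'}-\ell_\sigma)\circ\ord=(\ell_{\sigma'}-\ell_\sigma)\circ\ord+\delta_{\sigma'}\log\Bigl(1+\sum_{m\in B_{\sigma'}\smallsetminus0}|z^m|^2\Bigr).\]
We may include $f_\sigma$ among them. There are two cases.
\begin{itemize}
\item If $\tau\subseteq\sigma'$, then $p\in U_{\sigma'}$. The form $\ell_{\sigma'}-\ell_\sigma$ vanishes on $\tau$. So the first summand is a real combination of functions $\log|z^m|$ with $m\in\tau^\perp$, and it is pluriharmonic near $p$. The second summand is the restriction of a Fubini--Study potential under an embedding of $U_{\sigma'}$. Hence $f_{\sigma'}$ is continuous and strictly psh near $p$.
\item If $\tau\not\subseteq\sigma'$, then some ray of $\tau$ is not in $\sigma'$. We have $\ell_\sigma=h$ on $\tau$. By Lemma \ref{deltas}, each form $\ell_{\sigma',m}-\ell_\sigma$ is non-positive on all the rays of $\tau$ and negative on at least one. By \eqref{limit} and \eqref{sandwich}, $f_{\sigma'}$ tends to $-\infty$ at $p$. So it is smaller than $f_\sigma$ near $p$ and may be discarded.
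\end{itemize}
Thus $\Psi_\sigma$ is, near $p$, a finite maximum of continuous strictly psh functions.

The difference $\Psi_\sigma-\Psi_{\sigma'}=(\ell_{\sigma'}-\ell_\sigma)\circ\ord$ is pluriharmonic on $U_\sigma\cap U_{\sigma'}=U_{\sigma\cap\sigma'}$, as in the first case. Finally, $\Psi_{g\sigma}\circ g=\chi(g)\Psi_\sigma$.
\end{proof}

By Lemma \ref{descent}, $\wt Y$ has a $\chi$-potential. The other hypotheses of Proposition \ref{resolution} were checked at the end of Section \ref{secquot}. We have proved:

\begin{theo}\label{theolck}
There is a finite composition of blow-ups $M\to Y$, with centres lying over $Y\smallsetminus Y^\circ$, such that $M$ is a compact strict LCK manifold of dimension $n$. Its Lee class is a non-zero multiple of the class of the covering induced by $\wt Y\to Y$.
\end{theo}

\section{Main Theorem}

It remains to compute the fundamental group of the manifold $M$ of Theorem \ref{theolck}.

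\begin{prop}\label{pione}
We have $\pi_1(M)\cong\Delta/\Gamma_\tor=(\Gamma/\Gamma_\tor)\times\ZZ$.
\end{prop}
\begin{proof}
We regard $Y^\circ$ as an open subset of $M$. Its complement is a proper analytic subset, so $\pi_1(Y^\circ)\to\pi_1(M)$ is surjective. Let $K$ be the kernel. Since $X\cap T=(N_\RR/N)\times D$ and $D$ is convex, there is an exact sequence
\[1\to N\to\pi_1(Y^\circ)\to\Delta\to1.\]
We must show that $K$ is the preimage of $\Gamma_\tor$.

All stabilizers of points of $X$ lie in $\Gamma_\tor$. So $X/\Gamma_\tor\to Y$ is an unramified covering with group $\Delta/\Gamma_\tor$. Pulling it back to $M$ shows that $\pi_1(Y^\circ)\to\Delta/\Gamma_\tor$ factors through $\pi_1(M)$. Hence $K$ is contained in the preimage of $\Gamma_\tor$.

For the converse we use holomorphic discs. A holomorphic disc in $Y$ which lies in $Y^\circ$ away from its centre lifts to $M$, by the universal property of blow-ups. So its boundary loop belongs to $K$.

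Let $v\in N\cap D^\circ$, and write $t\mapsto t^v$ for the associated one-parameter subgroup of $T$. As $v$ is in the support of $\Sigma$, for every $z\in T$ the map $t\mapsto t^vz$ extends holomorphically over $t=0$, with value in $\partial X$. For small $|t|$ it defines a disc in $X$ whose boundary loop represents $v\in N$. The lattice points of a non-empty open cone generate $N$, and so $N\subseteq K$.

Now let $\gamma\in\Gamma$ be a non-trivial element of finite order, so that $\gamma^2=1$. Let $w\in N_\RR$ be a lift of $c(\gamma)$. Then $v:=w+\gamma w$ lies in $N$ and is fixed by $\gamma$. The fixed subspace of $\gamma$ in $N_\RR$ is rational. It meets $D^\circ$, since $\gamma$ fixes a point of $\HH^3$ and the vector $e_*\in F$. So it contains a point of $N\cap D^\circ$. Adding a large multiple of this point to $w$, we may assume that $v\in D^\circ$.

Let $z\in T$ be the point $(w/2,0)$. Since $\gamma(w/2)+w=w/2+v/2$, we have $\gamma\cdot z=(-1)^vz$. Therefore
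\[\gamma\cdot(t^vz)=(-t)^vz.\]
So the image of the disc $t\mapsto t^vz$ in $Y$ is a holomorphic function of $t^2$. The boundary loop of the resulting disc lifts to a path from $t^vz$ to $\gamma\cdot(t^vz)$. It thus gives an element of $K$ mapping to $\gamma$. This proves the reverse inclusion.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For (1), choose $\Gamma$ with $\Gamma/\Gamma_\tor\cong G$ by Theorem \ref{PP}, and apply Theorem \ref{theolck} and Proposition \ref{pione}.

For (2), let $\Pi$ be the group and let $\zeta$ be the central element. There is a homomorphism $\nu:\Pi\to\ZZ$ with $\nu(\zeta)\neq0$. The group $G=\Pi/\langle\zeta\rangle$ is finitely presented, and the projection together with $\nu$ embeds $\Pi$ in $G\times\ZZ$. The image surjects onto $G$ and contains $\{1\}\times\nu(\zeta)\ZZ$, so it has finite index. Take the corresponding finite covering of the manifold given by (1). The pull-back of the metric is again strict LCK.

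For (3), consider the free commutative dg-algebra on generators of degree one
\[A=\Lambda(t,x,y_1,\dots,y_{k-1}),\qquad dt=dx=dy_1=0,\qquad dy_j=x\,y_{j-1}\ \text{ for }j\geq2.\]
By the theorems of Malcev and Nomizu \cite{Nom}, it is a model of $L\times S^1$ for a compact nilmanifold $L$, where $t$ corresponds to the circle. Take $M$ as in (1) with $G=\pi_1(L)$. The classifying map $M\to L\times S^1$ induces an isomorphism on $H^1$ and an injection on $H^2$. Hence it identifies Massey products of classes of degree one (see \cite[Section 5]{Cir}). So it suffices to show that the $k$-tuple product $\langle x,\dots,x,y_1\rangle$ is defined in $A$ and does not contain zero.

A defining system is given by $x_{i,j}=0$ for $i<j<k$ and $x_{i,k}=\pm y_{k-i+1}$ for $i\geq2$. It yields the cocycle $\pm x\,y_{k-1}$. Give $t$ and $x$ weight $1$, and give $y_j$ weight $j$. The differential preserves weights, and it is injective on the elements of degree one and weight at least two. By induction on $j-i$, in any defining system the element $x_{i,j}$ has components of weight at most $j-i+1$, and its component of weight $j-i+1$ does not depend on the system. Hence every cocycle representing the product has $\pm x\,y_{k-1}$ as its component of weight $k$. This is not exact, since $A$ has no non-zero element of degree one and weight $k$.
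\end{proof}

The Siu--Beauville theorem states that a compact Kähler manifold whose fundamental group surjects onto that of a compact curve of genus at least two fibres holomorphically over such a curve (see \cite{ABCKT}). Taking $G$ to be a surface group, the following shows that this is false for LCK manifolds.

\begin{prop}\label{nofibration}
Every holomorphic map from the manifold $M$ of Theorem \ref{theolck} to a compact curve of genus at least two is constant.
\end{prop}
\begin{proof}
The group $N=\pi_1(X\cap T)$ dies in $\pi_1(M)$. So the induced map on $X\cap T$ lifts to a holomorphic function with values in the unit disc. Let $\sum a_mz^m$ be its Laurent expansion. The Cauchy estimates give $|a_m|\leq e^{m(\xi)}$ for all $\xi\in V\times F$. Hence $a_m=0$ unless $m$ vanishes on $F$. A rational linear form on $\Lambda$ which vanishes on $E'$ also vanishes on its Galois conjugate $E$. So only $m=0$ occurs, and the map is constant on the dense subset $Y^\circ$.
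\end{proof}

\end{document}
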